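\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pal}{\operatorname{Pal}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\poly}{\operatorname{poly}}

\title{Distributed $(\Delta+1)$-Coloring in $(\log\log n)^{3/2+o(1)}$ Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}
\noindent
We show that $(\Delta+1)$-coloring can be solved in the LOCAL model in $(\log\log n)^{3/2+o(1)}$ rounds with randomization, and in $\log^{3/2+o(1)} n$ rounds deterministically. The best previous exponent in both settings was $5/3$, due to Ghaffari and Grunau [FOCS'24]. We also obtain a deterministic bound of $\log^{1+o(1)}\Delta\cdot\log n$ rounds, improving the $O(\log^2\Delta\cdot\log n)$ bound of Ghaffari and Kuhn [FOCS'21]. All three results hold for $(\deg+1)$-list-coloring with an arbitrary color space. The new ingredient is a rounding method in which vertices work on staggered schedules. It derandomizes a color trial in time almost linear, rather than quadratic, in the logarithm of the palette size.

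\medskip
\noindent Additional Key Words and Phrases: LOCAL Model, List-Coloring, Local Rounding, Derandomization

\section{Introduction}
Let $G=(V,E)$ be a graph with $n$ vertices and maximum degree $\Delta$. In the \emph{$(\deg+1)$-list-coloring} problem, each vertex $v$ has a palette $\pal(v)$ of more than $\deg(v)$ integers. It must select a color from this palette so that adjacent vertices receive different colors. When every palette is $\{1,\dots,\Delta+1\}$, this is $(\Delta+1)$-coloring.

We work in the $\mathsf{LOCAL}$ model. The vertices have distinct $O(\log n)$-bit identifiers and know $n$ and $\Delta$. They communicate along the edges in synchronous rounds, with no limit on message size or local computation. We write w.h.p.\ for probability at least $1-n^{-c}$, where $c$ is any prescribed constant. Logarithms are to base 2, $[N]=\{0,\dots,N-1\}$, and $\widetilde O(f)$ means $f\cdot\poly(\log f)$.

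\subsection{Previous results on distributed graph coloring}
Harris, Schneider, and Su~\cite{HSS} gave the first sublogarithmic algorithm for $(\Delta+1)$-coloring. It is randomized and takes $O(\sqrt{\log\Delta})+2^{O(\sqrt{\log\log n})}$ rounds. Chang, Li, and Pettie~\cite{CLP} then reduced the problem to deterministic $(\deg+1)$-list-coloring on graphs with $\poly(\log n)$ vertices. Halld\'orsson, Kuhn, Nolin, and Tonoyan~\cite{HKNT} extended this approach to $(\deg+1)$-list-coloring itself. Conversely, the randomized complexity of $(\Delta+1)$-coloring is at least its deterministic complexity on graphs with $\Theta(\sqrt{\log n})$ vertices~\cite{CKP}.

Later progress has therefore come from deterministic algorithms. Rozho\v{n} and Ghaffari~\cite{RG} reached polylogarithmic time, and Ghaffari and Kuhn~\cite{GK} reached $O(\log^2\Delta\cdot\log n)$. Ghaffari and Grunau obtained $\widetilde O(\log^2 n)$~\cite{GG23} and then $\widetilde O(\log^{5/3}n)$~\cite{GG24}, through algorithms for maximal independent set (MIS). Table~\ref{tab} compares these bounds with ours.

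\begin{table}[h]
\centering
\begin{tabular}{|l|lr|lr|}\hline
Bounds & Randomized & & Deterministic & \\ \hline
Upper & $(\log\log n)^{3/2+o(1)}$ & [This paper] & $\log^{3/2+o(1)}n$ & [This paper]\\
 & $\widetilde O((\log\log n)^{5/3})$ & \cite{GG24} & $\widetilde O(\log^{5/3}n)$ & \cite{GG24}\\
 & $\widetilde O((\log\log n)^{2})$ & \cite{GG23} & $\widetilde O(\log^{2}n)$ & \cite{GG23}\\
 & $O((\log\log n)^3)$ & \cite{GK} & $\log^{1+o(1)}\Delta\cdot\log n$ & [This paper]\\
 & $2^{O(\sqrt{\log\log n})}$ & \cite{CLP} & $O(\log^2\Delta\cdot\log n)$ & \cite{GK}\\
 & $O(\sqrt{\log\Delta})+2^{O(\sqrt{\log\log n})}$ & \cite{HSS} & $O(\sqrt\Delta+\log^*n)$ & \cite{FK}\\ \hline
Lower & $\Omega(\log^*n)$ & \cite{Naor} & $\Omega(\log^*n)$ & \cite{Linial}\\ \hline
\end{tabular}
\medskip
\caption{Round complexity of $(\Delta+1)$-coloring}\label{tab}
\end{table}

\subsection{Our contributions}
We lower the exponent from $5/3$ to $3/2+o(1)$, with no assumption on the degrees or on the color space.

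\begin{theorem}\label{thm:rand}
A randomized algorithm solves $(\deg+1)$-list-coloring w.h.p.\ in
$$(\log\log n)^{3/2}\cdot 2^{O(\sqrt{\log\log\log n})}$$
rounds.
\end{theorem}

\begin{theorem}\label{thm:det}
A deterministic algorithm solves $(\deg+1)$-list-coloring in $\log^{3/2}n\cdot 2^{O(\sqrt{\log\log n})}$ rounds.
\end{theorem}

\begin{theorem}\label{thm:delta}
For $\Delta\ge4$, a deterministic algorithm solves $(\deg+1)$-list-coloring in $\log\Delta\cdot 2^{O(\sqrt{\log\log\Delta})}\cdot\log n$ rounds.
\end{theorem}

Applied to the line graph, the theorems give the same bounds for $(2\Delta-1)$-edge-coloring.

\subsection{Technical summary}
Suppose first that every palette is $\{0,1\}^k$, and that we want a coloring with about as few monochromatic edges as a random one. Local rounding~\cite{GK,FGGKR} fixes the colors one bit at a time by conditional expectations. Two neighbors that fix a bit simultaneously may increase the expected number of conflicts. Keeping this loss to a factor $1+1/k$ per bit takes about $k$ rounds per bit, and so $k^2$ rounds in total.

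Our starting point is that simultaneous moves are harmless if one endpoint is ahead of the other. If $u$ has fixed more bits than $v$, then the next bit of $u$ has no effect on the probability that they collide. So we cut each color into $r$ digits, fix the digits recursively with loss $1+1/r$ each, and delay each vertex by one of $O(r)$ offsets. Only an $O(1/r)$ fraction of the edges join vertices with equal offsets. These edges lose a factor $(1+1/r)^r\le e$ and the others lose nothing, so the total loss is again $1+1/r$. The delays cost a constant factor in time per level of recursion. Taking $r\approx 2^{\sqrt{\log k}}$ gives $k^{1+o(1)}$ rounds.

Arbitrary palettes raise two difficulties. First, the choice of the leading vertex now affects the collision probability. We express its effect by \emph{product terms}, which can be rounded almost without loss if one factor is measured in an $L^p$ norm with $p$ slightly above 1. Second, neighbors have no common way to write their colors as short strings. Each vertex therefore uses ranks in its own sorted palette. The conflicting pairs of ranks then lie along monotone curves, which we call \emph{tracks}.

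Finally, low-diameter clusters reduce palettes to size $2^{O(\sqrt{\log n})}$ before each trial. A trial then takes $\log^{1/2+o(1)}n$ rounds and colors a constant fraction of its participants.

\subsection{Overview}
Section~\ref{sec:related} identifies the earlier ideas that we use. Section~\ref{sec:decomp} collects the basic rounding and clustering tools, and Section~\ref{sec:outline} states the algorithm. Section~\ref{sec:round}, the main part of the paper, develops staggered rounding. Section~\ref{sec:trial} turns it into a color trial. Section~\ref{sec:solve} proves Theorems~\ref{thm:rand} and~\ref{thm:det}, and Section~\ref{sec:low} proves Theorem~\ref{thm:delta}.

\section{Related work}\label{sec:related}
Deterministic local rounding was developed by Fischer~\cite{Fischer} for matchings, by Ghaffari and Kuhn~\cite{GK} for coloring, and by Faour et al.~\cite{FGGKR} for general pairwise costs. Lemmas~\ref{lem:step} and~\ref{lem:bits} are versions of their method. The arbdefective colorings of Barenboim and Elkin~\cite{BE} already exploit the advantage of choosing after one's neighbors. Recursive splitting of palettes appears in~\cite{Kuhn20}, and the edge cost $1/|\pal(u)|+1/|\pal(v)|$ appears in~\cite{BKM}. Initial delays are a classical way to avoid collisions in packet routing~\cite{LMR}.

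The closest work is that of Ghaffari and Grunau. Rounding inside clusters before rounding locally comes from~\cite{GG23}. Our clustering is the one of~\cite{GG24}, which derandomizes the head starts of Miller, Peng, and Xu~\cite{MPX}. In particular, Lemmas~\ref{lem:clusters} and~\ref{lem:sample} and the recursion in Algorithm~\ref{alg:refine} are adapted from~\cite{GG24}. We include proofs in the form that we need. The improvement in the exponent comes from Section~\ref{sec:round}.

Our randomized algorithm uses graph shattering~\cite{BEPS}. Ghaffari, Halld\'orsson, Maus, and Nolin~\cite{GHMN} recently found and repaired gaps in several published shattering arguments. The case we need is simple, and we prove it directly.

\section{Basic rounding and network decomposition}\label{sec:decomp}
We denote by $q$ the size of the identifier space. Apart from the clustering, all our subroutines need only a proper $q$-coloring in place of identifiers.

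\begin{lemma}[\cite{Kuhn09,KS}; see also \cite{FGGKR}]\label{lem:defect}
Given nonnegative edge weights and $\eta\in(0,1)$, one can compute deterministically in $O(\log^*q)$ rounds a coloring with $O(\eta^{-2})$ colors whose monochromatic edges carry at most an $\eta$ fraction of the total weight.
\end{lemma}

In a \emph{rounding instance}, each vertex owns finitely many variables with finite ranges, and there is a finite family of real-valued \emph{terms}. A \emph{unary} term is a function of all the variables of one vertex. A \emph{binary} term is a function of two variables, one at each endpoint of an edge. A term is known to the vertices it involves. Expectations and norms refer to independent uniform values of the variables.

\begin{lemma}\label{lem:step}
For $\eta\in(0,1)$, in $O(\eta^{-2}+\log^*q)$ rounds one can fix the variables so that the sum of the terms is at most its expectation plus $2\eta\sum_{K\text{ binary}}\max|K|$.
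\end{lemma}
\begin{proof}
Give each edge the weight $\sum\max|K|$, summed over its terms, and apply Lemma~\ref{lem:defect}. Set aside the terms on monochromatic edges. Each exceeds its expectation by at most $2\max|K|$. Now process the color classes in turn. Each vertex fixes its variables to minimize the conditional expectation of the remaining terms that involve it. No remaining term involves two vertices of one class, so the conditional expectation of their sum never increases.
\end{proof}

\begin{lemma}\label{lem:bits}
Suppose that all variables have range $[2^m]$ and all binary terms are nonnegative. For $\delta\in(0,1]$, in $\poly(m/\delta)\log^*q$ rounds one can fix the variables so that the sum of the terms is at most
$$\sum_{f\text{ unary}}\bE f+(1+\delta)\sum_{K\text{ binary}}\bE K.$$
\end{lemma}
\begin{proof}
Let $\eta=\delta/(16m)$. Let $\Phi_i$ be the expectation of $\sum f+(1+8\eta)^{m-i}\sum K$, conditioned on the first $i$ bits of every variable. Fix the $i^{\text{th}}$ bits by applying Lemma~\ref{lem:step} to the summands of $\Phi_i$. A nonnegative function of two bits is at most four times its mean, so $\Phi_i\le\Phi_{i-1}$. Finally, $(1+8\eta)^m\le1+\delta$.
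\end{proof}

We next describe the clusters. Distances are always measured in $G$, including its colored vertices.

\begin{definition}[Head starts]
Let $\varphi:V\to[2^m]$. The \emph{center} of $u$ is a vertex $c$ maximizing $3\varphi(c)-\dist(u,c)$, with ties broken by identifier. Vertices with the same center form a \emph{cluster}. We write $A_\varphi(v,t)$ for the set of maximizers of $\varphi$ among the vertices at distance exactly $t$ from $v$.
\end{definition}

\begin{lemma}\label{lem:clusters}
Let $D=3\cdot2^m$. Every vertex is within distance $D-3$ of its center, and the neighbors of $v$ lie in at most $\sum_{t=0}^D|A_\varphi(v,t)|$ clusters.
\end{lemma}
\begin{proof}
The first claim follows by comparing with $c=u$. Let a neighbor $u$ of $v$ have center $c$, and put $t=\dist(v,c)\le D$. Every $c'$ at distance $t$ from $v$ has $\dist(u,c')\le\dist(u,c)+2$. Hence $\varphi(c')\le\varphi(c)$, and so $c\in A_\varphi(v,t)$.
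\end{proof}

The head starts are computed one bit at a time by the following sampling lemma.

\begin{lemma}\label{lem:sample}
Let $\beta\in(0,1/2]$ and $B=2^K$, where $K\ge C/\beta^2$ for a sufficiently large constant $C$. Consider an indexed family of sets $A\subseteq V$ of size at most $B$, each known to a vertex within distance $D$ of all its elements. In $DK\poly(1/\beta)\log^*q$ rounds one can find $S\subseteq V$ such that all but a $B^{-\beta/8}$ fraction of the sets satisfy
\begin{equation}\label{eq:sample}
|A\cap S|\le B^{1/2+\beta},\qquad\text{and}\qquad A\cap S\neq\emptyset\ \text{ if }|A|>B^{1/2+\beta}.
\end{equation}
\end{lemma}
\begin{proof}
Put $\eta=\beta/2000$ and $c=\eta^{-2}$, so that $B^{\beta/2}\ge40c$. Each vertex $u$ starts with $x_u=B^{-1/2}$ and is \emph{live} while $x_u<1$. In each of $\lceil25K\rceil$ steps, every live vertex chooses a sign $s_u$ and multiplies $x_u$ by $1+s_u/2$. The set $S$ consists of the vertices that are no longer live at the end.

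For each $A$, with live part $A'$ at the start of a step, define
$$X=c+\sum_{u\in A}x_u,\quad Y=c+\sum_{u\in A'}\sqrt{x_u},\quad
\xi=\frac1X\sum_{u\in A'}s_ux_u,\quad \zeta=\frac1Y\sum_{u\in A'}s_u\sqrt{x_u}.$$
We also keep a weight $w_A$, initially 1, which each step multiplies by $1+|\xi|+|\zeta|$.

Expand $\xi^2+\zeta^2$. Its diagonal part is at most $2/c=2\eta^2$. The other terms are binary, have mean zero, and have absolute values summing to at most 2. So Lemma~\ref{lem:step}, run on the power graph $G^{2D}$ with parameter $\eta^2$, finds signs with $\sum w_A(\xi^2+\zeta^2)\le6\eta^2\sum w_A$. By Cauchy--Schwarz, $\sum w_A$ grows by a factor of at most $1+4\eta$ per step, hence by at most $B^{\beta/8}$ in total. Thus all but a $B^{-\beta/8}$ fraction of the sets end with $w_A\le B^{\beta/4}$.

Consider such a set. A step multiplies $X$ by $1+\xi/2$, which lies between $(1+|\xi|)^{-1}$ and $1+|\xi|$. At the end, therefore,
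$$|A|B^{-1/2-\beta/4}\le X\le(c+B^{1/2})B^{\beta/4}\le B^{1/2+\beta}.$$
Since $|A\cap S|\le X$, the first condition holds. Next, $\sqrt{1+s/2}=\mu+\nu s$ for $s=\pm1$, where $0<\nu<\mu<0.97$. So a step replaces $Y$ by at most $c+0.97(1+|\zeta|)Y$. As $0.97^{25K}\le1/B$, at the end we have $Y\le((c+B)/B+34c)w_A\le40cB^{\beta/4}$. If $A\cap S=\emptyset$, then $X\le Y$, and so $|A|\le40cB^{1/2+\beta/2}\le B^{1/2+\beta}$.
\end{proof}

\section{Full algorithm outline}\label{sec:outline}
When a vertex is colored, its color is deleted from the palettes of its neighbors. Every uncolored vertex thus always has more colors than uncolored neighbors. We may assume that $n$ exceeds a large constant. The deterministic algorithm uses the parameters
$$L=\log n,\qquad m=\lceil\tfrac12\log L\rceil,\qquad\beta=1/m,\qquad D=3\cdot2^m,\qquad B_j=2^{L(1/2+\beta)^j}\quad(0\le j\le m).$$
A vertex $v$ is \emph{$j$-good} for $\varphi$ if $|A_\varphi(v,t)|\le B_j$ for all $0\le t\le D$. Every vertex is $0$-good for every $\varphi$.

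\begin{algorithm}[H]
\begin{algorithmic}[1]
\FOR{$i=1,\dots,8m$}
\STATE Call $\textsc{Refine}(0,\varphi\equiv0,\{\text{uncolored vertices}\})$.
\ENDFOR
\end{algorithmic}
\caption{The deterministic algorithm}\label{alg:main}
\end{algorithm}

\begin{algorithm}[H]
\begin{algorithmic}[1]
\IF{$j=m$}
\STATE Form the clusters of $\varphi$.
\STATE Run $\Theta(\sqrt L)$ color trials (Lemma~\ref{lem:trial}), each on the uncolored vertices of $U$.
\ELSE
\FOR{$i=1,2$}
\STATE Remove the colored vertices from $U$.
\STATE Get $S$ from Lemma~\ref{lem:sample} with $B=B_j$ and the sets $A_\varphi(v,t)$, for $v\in U$ and $0\le t\le D$.
\STATE Let $\varphi'=2\varphi+\one_S$, and let $U'$ be the set of vertices of $U$ that are $(j+1)$-good for $\varphi'$.
\STATE Call $\textsc{Refine}(j+1,\varphi',U')$.
\ENDFOR
\ENDIF
\end{algorithmic}
\caption{$\textsc{Refine}(j,\varphi,U)$, where $\varphi:V\to[2^j]$ and $U$ consists of $j$-good uncolored vertices}\label{alg:refine}
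\end{algorithm}

Every subroutine runs for a fixed number of rounds, so the vertices stay synchronized. The randomized algorithm first leaves only uncolored components of polylogarithmic size, and then runs Algorithm~\ref{alg:main} on each of them.

\section{The staggered rounding step}\label{sec:round}
A \emph{monotone matching} is a set of pairs $(x_1,y_1),\dots,(x_t,y_t)$ with $x_1<\dots<x_t$ and $y_1<\dots<y_t$. This section proves the following result.

\begin{theorem}\label{thm:round}
For each $k\ge2$ there is an integer $N\ge2^k$ with the following property. Suppose that each edge $uv$ carries a finite family of monotone matchings in $[N]^2$, and that there are $\Lambda$ matchings in total. Then in
$$T(k)=k\cdot2^{O(\sqrt{\log k})}\cdot\log^*q$$
rounds the vertices can choose values $x_v\in[N]$ such that at most $2\Lambda/N$ matchings contain the pair $(x_u,x_v)$ chosen on their edge.
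\end{theorem}

\subsection{Tracks and prices}
Let $h$ be the larger of $\lceil\sqrt{\log k}\rceil$ and a sufficiently large absolute constant. Set
$$r=2^h,\quad\epsilon=r^{-1},\quad\theta=r^{-3},\quad\gamma=r^{-1/2},\qquad N_j=2^{r^{j+1}},\quad p_j=1+j\theta/r\quad(0\le j\le h).$$
Then $N_{j+1}=N_j^r$, $N_h\ge2^k$, $h\gamma<1/4$, and $p_j\le1+\theta\le1/(1-\theta)$. The numerical estimates below use that $r$ is large.

A \emph{track} is a continuous plane curve along which both coordinates are nondecreasing. Rectangles are products of half-open intervals, and a pair $(x,y)$ of integers is identified with its \emph{cell} $[x,x+1)\times[y,y+1)$. The part of a track in a rectangle $R$ is a subcurve. Let $a(R)$ and $b(R)$ be the lengths of its horizontal and vertical projections. Both are additive under subdivision of $R$.

For positive exponents $\lambda=(\lambda_1,\lambda_2)$ with $\lambda_1+\lambda_2=1-\theta$, define
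$$g_\lambda(R)=a(R)^{\lambda_1}b(R)^{\lambda_2}.$$
If $R$ is subdivided into rectangles $R_i$, at most $t$ of which have $g_\lambda(R_i)>0$, then H\"older's inequality gives
\begin{equation}\label{eq:holder}
\sum_ig_\lambda(R_i)\le t^\theta g_\lambda(R).
\end{equation}

\begin{definition}[Prices]
An instance of \emph{level $j$} has variables with range $[N_j]$ and terms of the following three kinds.
\begin{enumerate}
\item A nonnegative \emph{unary term} $f$. Its price is $\bE f$.
\item A \emph{product term} $F(x)H(y)$, where $F,H\ge0$. Its price is $(1+\theta)\|F\|_1\|H\|_{p_j}$.
\item A \emph{track term} $w\,g_\lambda(\text{cell of }(x,y))$, given by a track, a weight $w\ge0$, and exponents $\lambda_1,\lambda_2>j\gamma$ with sum $1-\theta$. Its price is $(1+\epsilon)W$, where
$$W=w\,g_\lambda([0,N_j)^2)\,N_j^{\theta-2}.$$
\end{enumerate}
Here $x$ and $y$ are variables of two adjacent vertices, in either order.
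\end{definition}

\begin{proposition}\label{prop:levels}
For $0\le j\le h$ there is a deterministic algorithm $\mathcal A_j$ that fixes the variables of any level-$j$ instance so that the sum of the terms is at most the sum of their prices. The running times satisfy
$$T_0\le r^{O(1)}\log^*q,\qquad T_{j+1}\le O(r)\,T_j+r^{O(1)}\log^*q.$$
\end{proposition}

For $\mathcal A_0$ we use Lemma~\ref{lem:bits} with $\delta=\theta$. A product term has expectation $\|F\|_1\|H\|_1$. A track meets at most $2N_0$ cells, so by~\eqref{eq:holder} a track term has expectation at most $2^\theta W$. Since $(1+\theta)2^\theta\le1+\epsilon$, the prices are met.

For the rest of the induction, fix $j<h$ and write $P=N_j$, $N=P^r$, and $p=p_j$.

\subsection{Staggering the digits}
We first obtain a good bound for track terms and a weaker one for product terms.

\begin{lemma}\label{lem:stagger}
In $O(r)T_j+r^{O(1)}\log^*q$ rounds one can fix the variables of a level-$(j+1)$ instance so that the sum of the terms is at most the sum of the following \emph{modified prices}: $\bE f$ for a unary term, $2\|F\|_1\|H\|_p$ for a product term, and $(1+\epsilon/2)W$ for a track term.
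\end{lemma}

\begin{proof}
\emph{Offsets.} Each vertex $v$ first chooses an offset $o(v)\in[s]$, where $s=60r$. Consider a track term whose first variable belongs to $u$ and whose second belongs to $v$. Let $R_0=[0,N)^2$, and define the slope $\sigma=b(R_0)/a(R_0)$. (If either length is zero, the term vanishes and we discard it.) Call the term \emph{resonant} if
$$|o(v)-o(u)-\log_P\sigma|<2.$$
This condition is unchanged if we exchange $u$ and $v$ together with the two coordinates. For random offsets it has probability at most $4/s$. Apply Lemma~\ref{lem:step} with $\eta=1/(2s)$ to the binary terms $W\cdot\one[\text{resonant}]$. This gives offsets with
\begin{equation}\label{eq:resonant}
\sum_{\text{resonant}}W\le\frac5s\sum W=\frac\epsilon{12}\sum W.
\end{equation}

\emph{Schedule.} There are $r+s$ time slots, and $v$ is \emph{active} in slots $o(v)+1,\dots,o(v)+r$. In each slot, every active vertex fixes the next base-$P$ digit of each of its variables, starting from the most significant. It then announces these digits to its neighbors. So at any time each variable is confined to an interval, and each binary term to a rectangle.

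We assign each term a nonnegative \emph{potential}, which ends up equal to the value of the term. The potential after a slot is a function of the digits chosen in that slot. We will bound this function by a sum of level-$j$ terms whose total price is at most the potential before the slot. The digits are chosen by one call to $\mathcal A_j$ on all these terms together. Hence the total potential never increases, and it suffices to bound its initial value. In a slot where none of its vertices is active, a term keeps its potential.

\emph{Unary terms.} The potential is the conditional expectation. Its next value is a unary term whose price is its current value.

\emph{Product terms.} Suppose that $x$ and $y$ are confined to $I$ and $J$, and that $t$ slots remain in which both vertices are active. The potential is $(1+\theta)^t\|F\|_{1,I}\|H\|_{p,J}$, with norms taken under the uniform distributions on $I$ and $J$. If both vertices are active, the next potential is a level-$j$ product term whose price equals the current potential. If only one is active, it is a unary term, and by Jensen's inequality its expectation is at most the current potential. The initial potential is at most $2\|F\|_1\|H\|_p$.

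\emph{Track terms.} By symmetry assume $o(u)\le o(v)$. Put $z=\min(o(v)-o(u),r)$ and $Z=P^z$. The term passes through three phases: $u$ is active alone for $z$ slots, both vertices are active for $r-z$ slots, and $v$ is active alone for $z$ slots. Define
$$g=g_\lambda,\qquad g_+=\sigma^{-\gamma}g_{(\lambda_1-\gamma,\lambda_2+\gamma)},\qquad g_-=\sigma^{\gamma}g_{(\lambda_1+\gamma,\lambda_2-\gamma)},\qquad\tilde g=g_++g_-.$$
All these exponents exceed $j\gamma$. If $g(R)=0$, then all these functions vanish on $R$ and its subrectangles, and there is nothing to check. Otherwise let $\sigma(R)=b(R)/a(R)$, so that
$$g_\pm(R)=g(R)\,(\sigma(R)/\sigma)^{\pm\gamma}.$$
In particular $g_\pm(R_0)=g(R_0)$.

When $t$ slots of the middle phase remain, the rectangle $R$ has width $P^t$ and height $ZP^t$. Its potential is
$$\Psi_t(R)=\frac{w\,n_1^\theta}{Z}\,P^{(\theta-2)t}\bigl(c_t\,g(R)+d_t\,\tilde g(R)\bigr),$$
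where
$$n_1=\min(Z,\sigma+2),\qquad d_t=\frac{(1+2\epsilon)^t}{r^2},\qquad c_t=\begin{cases}(1+\epsilon)^t&\text{if the term is resonant,}\\(1+3\theta)^t&\text{otherwise.}\end{cases}$$
In the first phase, the potential is the conditional expectation of the value that $\Psi_{r-z}$ takes when the phase ends. In the last phase, it is the conditional expectation of the term itself. The slots of these two phases are handled as for unary terms. It remains to check the middle phase, the transition to the last phase, and the initial value.

\emph{The middle phase.} A slot selects one of the $P\times P$ children $R'$ of $R$. Rescale the axes so that the children are cells. This multiplies any $g_\lambda$ by a constant. So $g(R')$ is a level-$j$ track term with price $(1+\epsilon)P^{\theta-2}g(R)$, and likewise for $g_+$ and $g_-$. For a resonant term, this already expresses $\Psi_{t-1}(R')$ with price at most $\Psi_t(R)$. For a non-resonant term we need a better price for $g$, and we distinguish two cases.

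Suppose first that $b(R)$ is at most the height of a child. Then $g$ is nonzero on at most two rows $R_1,R_2$ of children, with indices $y_1,y_2$. Thus
$$g(R')=\sum_{i=1,2}\one[y=y_i]\,H_i(x),$$
where $(x,y)$ is the position of $R'$ and $H_i(x)$ is the value of $g$ on the child $(x,y_i)$. H\"older's inequality gives $\|H_i\|_p\le\|H_i\|_{1/(1-\theta)}\le P^{\theta-1}g(R_i)$. By~\eqref{eq:holder}, these product terms have total price at most
$$(1+\theta)P^{\theta-2}\bigl(g(R_1)+g(R_2)\bigr)\le(1+\theta)2^\theta P^{\theta-2}g(R)\le(1+3\theta)P^{\theta-2}g(R).$$
This suffices. The same argument, with columns, applies if $a(R)$ is at most the width of a child.

Otherwise $P^{t-1}<a(R)\le P^t$ and $ZP^{t-1}<b(R)\le ZP^t$, so $|\log_P\sigma(R)-z|<1$. As the middle phase is nonempty, $z=o(v)-o(u)$. The term is not resonant, so $\sigma(R)$ and $\sigma$ differ by a factor of at least $P$. Hence $\tilde g(R)\ge P^\gamma g(R)$, where $P^\gamma\ge2^{\sqrt r}\ge2r^2$. Since $c_{t-1}\le2$, we get $c_{t-1}g(R)\le d_{t-1}\tilde g(R)$. Therefore
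$$(1+\epsilon)\bigl(c_{t-1}g(R)+d_{t-1}\tilde g(R)\bigr)\le c_{t-1}g(R)+(1+2\epsilon)d_{t-1}\tilde g(R)\le c_tg(R)+d_t\tilde g(R),$$
and the prices of the three track terms suffice.

\emph{The transition.} When the last phase starts, $R$ has width 1 and height $Z$, so $b(R)\le\sigma(R)$. The number of its cells with $g>0$ is at most
$$\min(Z,b(R)+2)\le n_1\max(1,\sigma(R)/\sigma).$$
For every $\rho>0$, the weighted AM--GM inequality gives $\max(1,\rho)^\theta\le1+(\theta/\gamma)\rho^\gamma$. Also $\theta/\gamma\le d_0$. By~\eqref{eq:holder}, the conditional expectation of the term is at most
$$\frac{w\,n_1^\theta}{Z}\Bigl(g(R)+\frac\theta\gamma g_+(R)\Bigr)\le\Psi_0(R).$$
So the change of potential is not an increase.

\emph{The initial value.} The first phase selects one of $Z$ vertical strips of width $N/Z$. Since $a(R_0)\le N/\sigma$, at most $n_0=\min(Z,Z/\sigma+2)$ strips have $a>0$. We have $n_0n_1\le5Z$: if $\sigma\le1$ then $n_0n_1\le3Z$, and otherwise $n_0n_1\le(Z/\sigma)(\sigma+2)+2Z$. Apply~\eqref{eq:holder} to $g$, $g_+$ and $g_-$. The initial potential is at most
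$$\frac{w\,n_1^\theta}{Z}\Bigl(\frac NZ\Bigr)^{\theta-2}\frac{n_0^\theta}{Z}\,(c_r+2d_r)\,g(R_0)=\Bigl(\frac{n_0n_1}{Z}\Bigr)^{\theta}(c_r+2d_r)\,W\le5^\theta(c_r+2d_r)\,W.$$
Here $d_r\le8r^{-2}$. The bound is at most $3W$ for a resonant term, and at most $(1+O(r^{-2}))W\le(1+\epsilon/4)W$ otherwise. By~\eqref{eq:resonant}, the initial potentials of the track terms sum to at most $(1+\epsilon/2)\sum W$.
\end{proof}

\subsection{Restoring the price of product terms}
It remains to replace the factor 2 in Lemma~\ref{lem:stagger} by $1+\theta$. We do this by rounding many copies of each variable and then keeping one. The point is that concentration over the copies of a variable is a unary condition, and unary terms are rounded without loss.

\begin{proof}[Proof of Proposition~\ref{prop:levels}]
We construct $\mathcal A_{j+1}$. Let $p'=p_{j+1}$, $\tau=2^{r^5}$, and $M=\tau^3$. The algorithm has two stages.
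\begin{enumerate}
\item Create $M$ copies of each variable, and fix all copies using Lemma~\ref{lem:stagger}.
\item Select one copy of each variable, using Lemma~\ref{lem:bits} with range $[M]$ and $\delta=\theta/8$.
\end{enumerate}
The second stage takes $r^{O(1)}\log^*q$ rounds, as $\log M=3r^5$. Let a bar denote the average over a uniformly random selection of copies. After the second stage, the sum of the original terms is at most
$$\sum_{f\text{ unary}}\bar f+(1+\theta/8)\sum_{K\text{ binary}}\bar K.$$
We bound each summand by terms on the copies, whose modified prices total at most the price of the original term. These terms are the input to the first stage.

For a unary term, $\bar f$ is unary and has the same expectation as $f$. For a track term, $\bar K$ is a sum of $M^2$ track terms of weight $w/M^2$, and $(1+\theta/8)(1+\epsilon/2)\le1+\epsilon$.

For a nonzero product term, scale so that $\|F\|_1=\|H\|_{p'}=1$. Write $H=H_1+H_2$, where $H_1=H\cdot\one[H\le\tau]$. Since $F\le N$, we have
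\begin{equation}\label{eq:split}
\bar K=\bar F\bar H\le(1+\theta/4)\bar F+N\tau\cdot\one[\bar H_1>1+\theta/4]+\bar F\bar H_2.
\end{equation}
The first summand is unary, with expectation $1+\theta/4$.

The second summand is also unary. As $0\le H_1\le\tau$ and $\bE H_1\le1$, Hoeffding's inequality bounds its expectation by $N\tau\exp(-\tau\theta^2/8)$. This is at most $\theta/8$, because $\log N\le r^{h+1}\le2^r$.

The third summand is a sum of $M^2$ product terms with total modified price $2\|H_2\|_p$. From $H_2^p\le\tau^{p-p'}H^{p'}$ and $p\le2$ we get
$$\|H_2\|_p\le\tau^{-\theta/(2r)}=2^{-r/2}\le\theta/16.$$

So the right side of~\eqref{eq:split} has modified price at most $1+\theta/2$. Since $(1+\theta/8)(1+\theta/2)\le1+\theta$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Take $N=N_h$. For each monotone matching, draw a track that crosses each of its cells diagonally from corner to corner. Use the track term with $w=1$ and $\lambda_1=\lambda_2=(1-\theta)/2>h\gamma$. This term is nonnegative and equals 1 on the matching. Its price is at most $(1+\epsilon)N^{1-\theta}N^{\theta-2}\le2/N$. Now run $\mathcal A_h$. It takes
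$$T_h\le(O(r))^h\,r^{O(1)}\log^*q=2^{h^2+O(h)}\log^*q=k\cdot2^{O(\sqrt{\log k})}\log^*q$$
rounds.
\end{proof}

\section{Coloring the clustered vertices}\label{sec:trial}
We first treat palettes that are already small.

\begin{lemma}\label{lem:small}
Let $U$ be a set of uncolored vertices, each with a nonempty set $\pal'(v)\subseteq\pal(v)$ of at most $2^k$ colors. Let $E'$ be the set of edges $uv$ of $G[U]$ with $\pal'(u)\cap\pal'(v)\ne\emptyset$. Suppose that
$$\sum_{uv\in E'}\Bigl(\frac1{|\pal'(u)|}+\frac1{|\pal'(v)|}\Bigr)\le66|U|.$$
Then a constant fraction of $U$ can be properly colored in $O(T(k))$ rounds.
\end{lemma}
\begin{proof}
Take $N$ from Theorem~\ref{thm:round}. Each vertex $v$ cuts $[N]$ into $|\pal'(v)|$ intervals of size at most $\ell_v=\lceil N/|\pal'(v)|\rceil$, and assigns them to its colors in increasing order. A value $x_v$ thus determines a tentative color.

For $uv\in E'$, the pairs of values that give equal colors form one rectangle per common color. These rectangles are disjoint and increasing in both coordinates. Classify a pair $(x,y)$ in the rectangle with lower left corner $(x_0,y_0)$ by the integer $(x-x_0)-(y-y_0)$. There are at most $\ell_u+\ell_v$ classes, and each is a monotone matching. Since $\ell_v\le2N/|\pal'(v)|$, Theorem~\ref{thm:round} gives tentative colors with at most $4\cdot66|U|=264|U|$ monochromatic edges.

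At least half of the vertices lie on at most $1056$ monochromatic edges. In the bounded-degree graph formed by these vertices and the monochromatic edges between them, compute an MIS in $O(\log^*q)$ rounds~\cite{Linial}. It has at least $|U|/2114$ vertices, and they keep their tentative colors.
\end{proof}

Clusters let us shrink large palettes so that Lemma~\ref{lem:small} applies.

\begin{lemma}[Color trial]\label{lem:trial}
Suppose that every vertex is within distance $D$ of the center of its cluster. Let $U$ be a set of uncolored vertices, each having neighbors in at most $B$ clusters, and let $Q=\lceil3B\log n\rceil$. Then a constant fraction of $U$ can be properly colored in $O(D+T(\lceil\log2Q\rceil))$ rounds.
\end{lemma}
\begin{proof}
We work in $G[U]$. For this trial, each vertex $v$ uses only $n_v=\deg_{G[U]}(v)+1$ of its colors. If $n_v<Q$, then $v$ is \emph{small} and takes these colors as $\pal'(v)$. Otherwise $v$ is \emph{large}. It cuts its sorted colors into $b_v=\lfloor n_v/Q\rfloor$ consecutive blocks with sizes in $[Q,2Q)$, one of which will become $\pal'(v)$.

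Two blocks \emph{meet} if the intervals that they span intersect. For large $u$ and $v$, at most $b_u+b_v$ pairs of their blocks meet. For large $v$, let $N^+(v)$ be the set of its large neighbors $u$ with $b_u\ge b_v$. The \emph{load} of a block $y$ of $v$ is
$$\sum_{u\in N^+(v)}\frac{\text{number of blocks of $u$ that meet $y$}}{b_u}.$$
The loads of the blocks of $v$ sum to at most $2n_v\le4Qb_v$. So at least half of them have load at most $8Q$. Call these blocks \emph{admissible}.

Imagine that each large vertex picks an admissible block uniformly at random. For a cluster $X$ and an admissible block $y$ of $v$, let $Y_{v,y,X}$ count the vertices of $N^+(v)\cap X$ whose chosen block meets $y$. Its mean $\mu_{v,y,X}$ satisfies $\sum_X\mu_{v,y,X}\le16Q$. A sum $Y$ of independent indicators with mean $\mu$ has $\bE2^Y\le e^\mu$, and so $P(Y\ge2\mu+3\log n)\le n^{-3}$. There are at most $n^2$ pairs $(v,y)$. Hence each cluster $X$ has a choice of admissible blocks for its own large vertices with
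$$Y_{v,y,X}\le2\mu_{v,y,X}+3\log n\qquad\text{for all }v,y.$$
Its center gathers the relevant data, finds such a choice, and announces it, in $O(D)$ rounds.

Each large $v$ now has at most $32Q+3B\log n\le33Q$ edges of $E'$ to $N^+(v)$. These cover all edges of $E'$ between large vertices, and each contributes at most $2/Q$ to the sum in Lemma~\ref{lem:small}. Charge every other edge of $E'$ to an endpoint $v$ minimizing $|\pal'(v)|$. This endpoint is small, and it receives fewer than $n_v$ charges of at most $2/n_v$ each. The sum is therefore at most $66|U|$, and Lemma~\ref{lem:small} applies.
\end{proof}

\section{Solving the recurrence}\label{sec:solve}
We return to the parameters of Section~\ref{sec:outline}. Since $(1+2/m)^m\le e^2$, they satisfy
\begin{equation}\label{eq:params}
\sqrt L\le2^m\le2\sqrt L,\qquad L\,2^{-j}\le\log B_j\le e^2L\,2^{-j}.
\end{equation}
In particular $\log B_j\ge\sqrt L/2\ge C/\beta^2$, as Lemma~\ref{lem:sample} requires. Define
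$$\rho_j=\tfrac14\cdot2^{-\beta L2^{-j}/8}.$$

\begin{lemma}\label{lem:refine}
A call to $\textsc{Refine}(j,\varphi,U)$ leaves at most $\rho_j|U|$ vertices of $U$ uncolored.
\end{lemma}
\begin{proof}
We use downward induction on $j$. For $j=m$, Lemma~\ref{lem:clusters} shows that Lemma~\ref{lem:trial} applies with $B=(D+1)B_m$. Since $\log(1/\rho_m)=O(\sqrt L)$, the $\Theta(\sqrt L)$ trials suffice.

Let $j<m$ and consider one of the two iterations. If $A=A_\varphi(v,t)$, then $A_{\varphi'}(v,t)$ equals $A\cap S$ when this set is nonempty, and equals $A$ otherwise. As $B_{j+1}=B_j^{1/2+\beta}$, the vertex $v$ is $(j+1)$-good whenever its $D+1$ sets satisfy~\eqref{eq:sample}. So the fraction of $U$ outside $U'$ is at most
$$(D+1)B_j^{-\beta/8}\le(D+1)\,2^{-\beta L2^{-j}/8}\le\rho_{j+1}.$$
The last inequality holds for large $n$, since $D=O(\sqrt L)$ and $\beta L2^{-j}\ge\sqrt L/(2m)$. By induction, each iteration leaves at most a $2\rho_{j+1}$ fraction uncolored, and $(2\rho_{j+1})^2=\rho_j$.
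\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Since $\rho_0^{8m}<1/n$, Algorithm~\ref{alg:main} colors every vertex. Consider one of its $8m$ top-level calls.

At depth $j<m$ there are $2^{j+1}$ applications of Lemma~\ref{lem:sample}. By~\eqref{eq:params} they take $DL\poly(m)\log^*q$ rounds together. At depth $m$ there are $2^m\cdot O(\sqrt L)=O(L)$ color trials. Each has $\log Q=O(\sqrt L)$, and so takes $\sqrt L\cdot2^{O(\sqrt{\log L})}\log^*q$ rounds. As $D=O(\sqrt L)$ and $m=O(\log L)$, the whole algorithm takes
\begin{equation}\label{eq:time}
\log^{3/2}n\cdot2^{O(\sqrt{\log\log n})}\cdot\log^*q
\end{equation}
rounds. For $q=\poly(n)$, the last factor is absorbed by the one before it.
\end{proof}

The algorithm runs independently on each connected component. So~\eqref{eq:time} remains valid when $n$ is only a known upper bound on the component sizes.

\begin{proof}[Proof of Theorem~\ref{thm:rand}]
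We use \cite[Theorem 1]{HKNT}, with $n$ as the upper bound on the degree. It gives an $O(\log^*n)$-round algorithm that computes a partial proper list-coloring, in which each vertex of degree at least $\log^7n$ is colored with probability $1-n^{-c}$, for any fixed $c$. By a union bound, w.h.p.\ the uncolored vertices induce a graph $G'$ of maximum degree at most $d=\lceil\log^7n\rceil$.

Next repeat the following step $t=O(\log d)$ times, where $(3/4)^t\le1/(8d^3)$. With probability $1/2$, each uncolored vertex tries a uniformly random color from its palette, and it keeps the color if no neighbor tries the same one. In expectation, the neighbors block at most half of its palette. So, whatever the history, an uncolored vertex succeeds with probability at least $1/4$. Given the history, these events are independent for vertices at pairwise distance at least 3 in $G'$. Thus any $\ell$ such vertices all stay uncolored with probability at most $(8d^3)^{-\ell}$.

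An uncolored component with more than $(d^2+1)\ell$ vertices contains such a set of size $\ell$ that is connected in $(G')^3$. To find it, repeatedly add a vertex of the component at distance exactly 3 from those already chosen. There are at most $n(4d^3)^\ell$ connected sets of size $\ell$ in $(G')^3$. Taking $\ell=\Theta(\log n)$, we conclude that w.h.p.\ all uncolored components have $O(\log^{15}n)$ vertices.

Finally run Algorithm~\ref{alg:main} with this size bound. By~\eqref{eq:time} it takes $(\log\log n)^{3/2}\cdot2^{O(\sqrt{\log\log\log n})}\cdot\log^*n$ rounds. The last factor is again absorbed, as is the time for the first two stages.
\end{proof}

\section{List-coloring low-degree graphs}\label{sec:low}
When $\Delta$ is small, it is faster to omit the clusters.

\begin{proof}[Proof of Theorem~\ref{thm:delta}]
Compute a proper coloring with $q=O(\Delta^2)$ colors in $O(\log^*n)$ rounds~\cite{Linial}. Let $U$ be the set of uncolored vertices, and let $\pal'(v)$ consist of $\deg_{G[U]}(v)+1$ colors of $\pal(v)$. The sum in Lemma~\ref{lem:small} is then at most $|U|$. With $k=\lceil\log(\Delta+1)\rceil$, the lemma colors a constant fraction of $U$ in $\log\Delta\cdot2^{O(\sqrt{\log\log\Delta})}$ rounds. After $O(\log n)$ repetitions no vertex remains.
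\end{proof}

\section{Conclusions}
A color trial can be derandomized in $k^{1+o(1)}$ rounds for palettes of size $2^k$, and this lowers the exponent for $(\Delta+1)$-coloring to $3/2+o(1)$. The natural target is $\widetilde O(\log n)$ rounds deterministically, and hence $\widetilde O(\log\log n)$ with randomization. We have neither reached nor ruled out this bound; the best lower bound remains $\Omega(\log^*n)$. Our running time balances about $k\log n$ rounds of trials against about $(\log^2n)/k$ rounds of clustering. A smaller exponent would follow from faster clustering, or from a trial that leaves a much smaller fraction of the vertices uncolored in the same time.

Our rounding theorem relies on the monotone structure of color conflicts, and it gives no new bound for MIS. It would be interesting to know whether arbitrary pairwise costs can also be rounded in $k^{1+o(1)}$ rounds.

\end{document}
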